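\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
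\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\sS}{\mathsf{S}}
\def\Ku{\mathrm{Ku}}
\def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}}
\def\RHom{R\mathrm{Hom}}
\def\cRHom{R\mathcal{H}om}
\def\Pic{\mathrm{Pic}}
\def\Perf{\mathrm{Perf}}
\def\Sym{\mathrm{Sym}}
\def\rk{\mathrm{rk}\,}
\def\ch{\mathrm{ch}}

\begin{document}

\title[The Kuznetsov component and Abel--Jacobi fibers]{Embedding the Kuznetsov component of a cubic threefold into its Fano moduli spaces, with applications}
\author{Claude}
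\date{Autonomous unpublished manuscript}

\begin{abstract}
Li, Lin, Pertusi and Zhao constructed Fano manifolds of arbitrarily large dimension as Abel--Jacobi fibers of moduli spaces of stable objects in the Kuznetsov component of a cubic threefold. We show that the universal family embeds the Kuznetsov component into the derived category of each of them. We give two applications. First, these manifolds have Picard number one, which was left open by Li--Lin--Pertusi--Zhao, and they determine the cubic threefold. Second, they have no vector fields and exactly fifteen moduli, given by the cubic and a point of its intermediate Jacobian. The proof compares the two sides of a Hecke correspondence along the ideal sheaf of a line.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The Kuznetsov component of a cubic threefold is a fractional Calabi--Yau category of dimension $5/3$. It is not the derived category of a variety, but its moduli spaces of stable objects resemble moduli spaces of vector bundles on a curve. A basic feature of the latter is that they remember the curve, through their derived categories, their periods and their deformations. In this paper we prove the three corresponding statements for cubic threefolds.

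Let $Y \subset \PP^{4}$ be a smooth cubic threefold with intermediate Jacobian $J$, and let $\Ku(Y) = \langle \cO_{Y}, \cO_{Y}(1)\rangle^{\perp} \subset \rD^{b}(Y)$. For a primitive numerical class $v$, let $\rM = \rM(v)$ be the moduli space of stable objects of $\Ku(Y)$ for the stability condition of \cite{BLMS23}. It is a smooth projective variety carrying a universal family $\cE$, and the second Chern class defines the Abel--Jacobi map $\alpha : \rM \to J$. We assume that $\dim \rM > 5$. This excludes only the Fano surface of lines and the blow-up of the theta divisor. Li, Lin, Pertusi and Zhao proved that $\alpha$ is then surjective, and that its general fiber is a Fano manifold with primitive canonical class (\cite{LLPZ24}). These fibers have dimensions $3, 9, 15, 17, 27, \ldots$, and they play the role of the moduli spaces of bundles with fixed determinant.

Our main result is that each of them contains $\Ku(Y)$.

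\begin{theoremletter}\label{thm:embedding}
Let $F$ be any fiber of $\alpha$ of dimension $\dim \rM - 5$. Then the functor
\[
	\Phi_{F} : \Ku(Y) \to \Perf(F), \qquad A \mapsto \cRHom(\cE, A)|_{F}
\]
is fully faithful. In particular, $\Ku(Y)$ is a semiorthogonal component of $\rD^{b}(F)$ for every smooth fiber $F$.
\end{theoremletter}

For curves, embedding theorems of this kind were obtained in rank two by Narasimhan and by Fonarev--Kuznetsov (\cite{Nar17, FK18}), in degree one by Belmans--Mukhopadhyay (\cite{BM19}), and in arbitrary coprime rank and degree by Lee--Moon (\cite{LM21}), under various assumptions on the curve. When $\dim F = 3$, the fiber turns out to be a prime Fano threefold of degree $14$, and Theorem \ref{thm:embedding} is a form of Kuznetsov's theorem relating these threefolds to cubics (\cite{Kuz04}). To our knowledge, the theorem is new in every higher dimension.

We draw two geometric consequences.

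\subsection{The Picard group and the Torelli theorem}

The moduli space of stable bundles with fixed determinant has Picard number one, and its intermediate Jacobian is the Jacobian of the curve (\cite{MN68, NR75}). In the cubic threefold case, the divisor classes on $F$ which are restricted from $\rM$ are proportional. This does not determine $\Pic(F)$, because the monodromy of $\alpha$ could be nontrivial. The following problem is left open in \cite[Section 1.2 and the paragraph before Theorem 7.10]{LLPZ24}.

\begin{question}\label{que:picard}
Does the general fiber of $\alpha$ have Picard number one?
\end{question}

The answer is yes, and we can also compute the third cohomology.

\begin{theoremletter}\label{thm:torelli}
Every smooth fiber $F$ is a Fano manifold with $\Pic(F) = \ZZ K_{F}$ and $b_{3}(F) = 10$. Its intermediate Jacobian is isomorphic to $J$, and the polarization induced by $-K_{F}$ is a multiple of the principal polarization. In particular, $F$ determines $Y$.
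\end{theoremletter}

\subsection{Deformations of the fibers}

Narasimhan and Ramanan showed that the moduli space of bundles with fixed determinant deforms only together with the curve (\cite{NR75}). Here the point of $J$ contributes five more parameters.

\begin{theoremletter}\label{thm:deformation}
Let $F = \alpha^{-1}(c)$ be a smooth fiber. Then $h^{1}(F, T_{F}) = 15$ and $\rH^{i}(F, T_{F}) = 0$ for $i \ne 1$. The family obtained by varying the pair $(Y, c)$ is a universal deformation of $F$.
\end{theoremletter}

\begin{remark}
In all three theorems, $Y$ is an arbitrary smooth cubic threefold. Theorem \ref{thm:deformation} shows that $\alpha$ has maximal variation, whereas the determinant map for a curve is isotrivial.
\end{remark}

\subsection{Sketch of proof}

We compute cohomology by passing from one side of a Hecke correspondence to the other. For curves, this technique is due to Narasimhan and Ramanan (\cite{NR75, Nar17}). In \cite{LM21} it is extended by wall-crossing to the case where the modification does not preserve stability, and in \cite{TT24, LM23} unstable loci are controlled by Teleman's quantization theorem (\cite{Tel00}). For cubic threefolds, correspondences given by extensions are used birationally in \cite{LLPZ24}. The main new difficulty is that $\Ext^{2}$ does not vanish for unstable objects. We therefore work with derived stacks, and use Halpern-Leistner's version of the quantization theorem (\cite{HL20}).

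\subsubsection{The Hecke correspondence}

The ideal sheaf $I_{\ell}$ of a line replaces the skyscraper sheaf of a point on a curve. An exact triangle $E' \to E \to I_{\ell}$ is determined either by a map $E \to I_{\ell}$ or by a map $I_{\ell} \to E'[1]$. The failure of full faithfulness on a pair $(I_{\ell}, B)$ is measured by the cohomology of $\cRHom(E', B)$ over the locus where $E$ is stable.

We do not follow the individual walls between the two descriptions. Instead, we construct three nested open sets in the stack of triangles. The smallest and the largest are defined in terms of $E$, and they have the same cohomology by quantization (Section \ref{sec:strata}). The middle one is defined in terms of $E'$, and its cohomology vanishes because of the scalar automorphisms of $E'$. Since an isomorphism factors through zero, the required vanishing follows (Section \ref{sec:embedding}). One small class needs an additional argument with instanton sheaves.

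\subsubsection{Passing to the fibers}

The whole argument can be twisted by any element of $\Pic^{0}(J)$. The Fourier--Mukai transform on $J$ then gives the vanishing on the fibers of $\alpha$.

\subsubsection{The applications}

Theorem \ref{thm:embedding} expresses the cohomology of $T_{F}$ and $\Omega_{F}$ in terms of the Hochschild cohomology and homology of $\Ku(Y)$. In Section \ref{sec:applications} we combine this with a monodromy argument to obtain Theorems \ref{thm:torelli} and \ref{thm:deformation}.

\subsection*{Conventions}
\begin{itemize}
\item The ground field is $\CC$. Categories and functors carry their natural dg enhancements, and pull-backs and tensor products are derived.
\item A \emph{smooth fiber} of $\alpha$ is a fiber over a regular value.
\item If $\cG$ and $\cG'$ are perfect complexes on $Y \times T$, then $\cRHom(\cG, \cG')$ denotes the derived push-forward of $\cG^{\vee} \otimes \cG'$ to $T$. An object on $Y$ is regarded as a constant family.
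\item $\sS$ is the Serre functor of $\Ku(Y)$, and $\Sigma$ is the Fano surface of lines on $Y$.
\end{itemize}

\section{Stable objects and their moduli spaces}\label{sec:moduli}

We first choose coordinates in which $\Ku(Y)$ looks like the derived category of a curve. Let $\sigma = (Z, \cP)$ be the stability condition of \cite{BLMS23}, and let $\omega = e^{2\pi i/3}$. The action of $\widetilde{\mathrm{GL}}{}_{2}^{+}(\RR)$ on $\sigma$ does not change the stable objects.

\begin{proposition}\label{prop:normalization}
After applying this action, we may assume the following.
\begin{enumerate}
\item The central charge $Z$ maps the numerical Grothendieck group isomorphically onto $\ZZ[\omega]$. We write $v = (r, d)$ if $Z(v) = r + d\omega$.
\item $\sS \cP(\phi) = \cP(\phi + 5/3)$ for all $\phi$.
\item For every line $\ell$, the sheaf $I_{\ell}$ is stable of class $(0, 1)$ and phase $2/3$.
\item $\chi((r, d), (r', d')) = -rr' + rd' - dd'$.
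\end{enumerate}
\end{proposition}

\begin{proof}
The numerical Grothendieck group has rank two, $\chi(I_{\ell}, I_{\ell}) = -1$, and $\sS^{3} \cong [5]$ (\cite{Kuz04, BMMS12}). By \cite{PY22}, $Z$ embeds this group as a lattice in $\CC$, the sheaves $I_{\ell}$ are stable of a common phase, and $\sS$ acts on $\sigma$ through an element of $\widetilde{\mathrm{GL}}{}_{2}^{+}(\RR)$. The cube of this element is the shift by five, so it is conjugate to the rotation adding $5/3$ to all phases. This gives (2). The image of $Z$ is now a rank one $\ZZ[\omega]$-module. The quadratic form $\chi(v, v)$ is $\sS$-invariant, hence proportional to $|Z(v)|^{2}$. Thus $Z(I_{\ell})$ generates the module, and after rotating and rescaling we obtain (1), (3), and $\chi(v, v) = -|Z(v)|^{2}$. Finally, $\sS I_{\ell}$ has class $(1, 1)$ and $\chi(I_{\ell}, \sS I_{\ell}) = -1$. These values determine the form in (4).
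\end{proof}

\begin{definition}
Let $\cA = \cP((-1/3, 2/3])$. For a nonzero object $E \in \cA$ of class $(r, d)$, we set $\rk E = r$, $\deg E = d$, and $\mu(E) = d/r \in \QQ \cup \{+\infty\}$. We call $E$ \emph{torsion-free} if it lies in $\cP((-1/3, 2/3))$.
\end{definition}

The rank is nonnegative on $\cA$, and the slope is an increasing function of the phase. The slopes $0$, $1$ and $+\infty$ correspond to the phases $0$, $1/3$ and $2/3$. Subobjects and quotients are always taken in $\cA$. Since $I_{\ell}$ is stable of maximal phase, it is a simple object of $\cA$.

By Serre duality, $\Ext^{i}(E, G) = 0$ for $E, G \in \cA$ and $i \ge 3$. Moreover,
\begin{equation}\label{eqn:ext2}
	\Ext^{2}(E, G)^{*} \cong \Hom(G, \sS E[-2]),
\end{equation}
and the functor $\sS[-2]$ lowers phases by $1/3$.

\begin{theorem}[\protect{\cite[Section 1.2]{LLPZ24}}]\label{thm:LLPZ}
For a primitive class $v$, the moduli space $\rM = \rM(v)$ is a smooth irreducible projective variety of dimension $1 - \chi(v, v)$. If $\dim \rM > 5$, then $\alpha : \rM \to J$ is surjective with connected fibers, and its general fiber is a Fano manifold with primitive canonical class.
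\end{theorem}

For $\dim \rM > 5$, Koll\'ar's theorem (\cite[Theorem 7.1]{Kol86}) therefore gives
\begin{equation}\label{eqn:pushforward}
	R\alpha_{*}\cO_{\rM} \cong \cO_{J}.
\end{equation}
A universal family $\cE$ exists because $\chi$ is unimodular and $v$ is primitive. As observed in \cite[Section 1.2]{LLPZ24}, Beauville's diagonal argument (\cite{Bea95}) shows that the K\"unneth components of $\ch(\cE)$ generate the ring $\rH^{*}(\rM, \QQ)$.

Let $\Xi \subset K_{0}(\Ku(Y))$ be the subgroup generated by the differences $[I_{\ell}] - [I_{\ell'}]$. For $\xi \in \Xi$ and any family $\cG$ of objects of $\Ku(Y)$, we have a line bundle $\lambda_{\xi} = \det \cRHom(\xi, \cG)$ on the base. It is multiplicative in exact triangles. The next lemma allows us to extend line bundles from $J$ to singular stacks of unstable objects.

\begin{lemma}\label{lem:pic0}
On $\rM$, we have $\{\lambda_{\xi} \mid \xi \in \Xi\} = \Pic^{0}(\rM) = \alpha^{*}\Pic^{0}(J)$.
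\end{lemma}

\begin{proof}
The only odd cohomology of $Y$ is $\rH^{3}$. By the generation statement above, the correspondence $\ch_{2}(\cE)$ induces a surjection $\rH^{3}(Y, \QQ) \to \rH^{1}(\rM, \QQ)$. Up to sign, this map is $\alpha^{*}$ on $\rH^{1}(J, \QQ) \cong \rH^{3}(Y, \QQ)$. This proves the second equality.

The morphism $\Sigma \to \Pic(\rM)$, $\ell \mapsto \det \cRHom(I_{\ell}, \cE)$, induces a homomorphism $\mathrm{Alb}(\Sigma) \to \Pic^{0}(\rM)$ whose image is $\{\lambda_{\xi}\}$. By Grothendieck--Riemann--Roch, its action on first homology is, up to sign, the composition of the isomorphism $\rH_{1}(\Sigma, \QQ) \cong \rH^{3}(Y, \QQ)$ of \cite{CG72} with the same surjection. Hence it is surjective.
\end{proof}

The functor $\DD(E) = E^{\vee} \otimes \cO_{Y}(-1)$ is an anti-autoequivalence of $\Ku(Y)$, by Serre duality on $Y$. It takes $\sigma$ to another Serre-invariant stability condition. All of these lie in one $\widetilde{\mathrm{GL}}{}_{2}^{+}(\RR)$-orbit (\cite{FP23}), so $\DD$ preserves stability.

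\begin{lemma}\label{lem:reduction}
Let $v$ be primitive with $\dim \rM(v) > 5$. Up to $\sS$, $\DD$ and shifts, we have $v = (r, d)$ with either $3 \le d < r$ or $(r, d) = (3, 2)$.
\end{lemma}

\begin{proof}
The functor $\sS$ acts on $\ZZ[\omega]$ as a rotation of order six. The functor $\DD$ transposes $\chi$, so it acts as a reflection. A fundamental sector for the resulting dihedral group is $r/2 \le d \le r$. The primitive classes in it with $d \le 2$ or $d = r$ are $(1, 1)$, $(2, 1)$ and $(3, 2)$. The first two give moduli spaces of dimensions $2$ and $4$.
\end{proof}

\section{Harder--Narasimhan strata}\label{sec:strata}

In this section, we show that certain unstable objects can be added to $\rM$ without changing the cohomology that we need.

\subsection{General theory}

For a class $w$ of positive rank, let $\fM(w)$ be the derived moduli stack of torsion-free objects of class $w$. We again denote its universal object by $\cE$. We use the standard properties of $\sigma$ in families (\cite{BLM21}, \cite[Section 7]{AHLH23}). Namely, $\fM(w)$ is open in the derived stack of perfect complexes on $Y$ (\cite{TV07}) and has affine diagonal, semistable objects of a given class in $\cA$ are bounded, the Harder--Narasimhan (HN) polygon is upper semicontinuous, and Quot spaces in $\cA$ satisfy the valuative criterion of properness.

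The tangent complex of $\fM(w)$ is $\cRHom(\cE, \cE)[1]$. It has amplitude in $[-1, 1]$, so $\fM(w)$ is quasi-smooth. If $w$ is primitive, the semistable locus is the smooth stack $\rM(w) \times B\GG_{m}$.

Let $G_{1}, \ldots, G_{s}$ be semistable objects of decreasing slopes. Let $\GG_{m}$ act on $G_{1} \oplus \cdots \oplus G_{s}$ with weight $i$ on $G_{i}$. The virtual normal space to the HN stratum at this point is $\bigoplus_{i < j}\RHom(G_{i}, G_{j})[1]$, and its determinant has weight
\begin{equation}\label{eqn:eta}
	\eta = -\sum_{i < j}(j - i)\chi(G_{i}, G_{j}) = -\sum_{k=1}^{s-1}\chi(G_{1} \oplus \cdots \oplus G_{k},\; G_{k+1} \oplus \cdots \oplus G_{s}).
\end{equation}

\begin{theorem}[Quantization]\label{thm:quantization}
Let $\fU \subset \fM(w)$ be an open substack which is a finite union of HN strata, and let $\cG$ be a perfect complex on $\fU$. Suppose that at each point $G_{1} \oplus \cdots \oplus G_{s}$ of $\fU$ as above with $s \ge 2$, all weights of $\cG$ are greater than $-\eta$. Then the restriction $R\Gamma(\fU, \cG) \to R\Gamma(\fU^{ss}, \cG)$ is an isomorphism.
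\end{theorem}

\begin{proof}
For a $\Theta$-stratification of a quasi-smooth stack, this is \cite[Proposition 2.1.3]{HL20}, in the numerical form stated in \cite[Proposition 2.2]{HL16}. Those papers use the inverse one-parameter subgroup, so their condition reads ``less than $\eta$''.

We recall why the HN strata are $\Theta$-strata for our weights. This can be checked on classical truncations. Take an HN polygon which is maximal in $\fU$, and let $\fS$ be the stack of filtered objects in $\fU$ whose graded pieces have the corresponding classes and weights. It is open and closed in the stack of all filtrations. By maximality, any filtration with these classes of an object of $\fU$ is its HN filtration. Hence $\fS \to \fU$ is injective on geometric points. It is unramified because $\Hom(G_{i}, G_{j}) = 0$ for $i < j$, and it is proper by boundedness and the valuative criterion. Thus it is a closed immersion. We remove its image and repeat.
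\end{proof}

The scalar automorphisms of objects decompose every quasi-coherent complex on an open substack $\fU \subset \fM(w)$ according to its \emph{scalar weight}. The universal object has scalar weight one, and $\lambda_{\xi}$ has scalar weight zero. Only the summand of scalar weight zero contributes to $R\Gamma(\fU, -)$.

Let $\cH$ be a perfect complex on $\fU$ of amplitude in $[0, 1]$. Its total space is $\pi : \VV(\cH) = \mathrm{Spec}\, \Sym\, \cH^{\vee} \to \fU$. Let $\pi^{\circ} : \VV(\cH)^{\circ} \to \fU$ be the complement of the zero section.

\begin{lemma}\label{lem:punctured}
Suppose that $\cH$ has rank $h$ and scalar weight $\epsilon = \pm 1$. Then there is an exact triangle
\[
	\cR \to \Sym\, \cH^{\vee} \to R\pi^{\circ}_{*}\cO,
\]
where the scalar weights of $\cR$ are of the form $\epsilon k$ with $k \ge h$. The summand of $\cR$ of scalar weight $\epsilon h$ is $\det \cH\,[-h]$.
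\end{lemma}

\begin{proof}
The complex $\cR$ is the local cohomology along the zero section. Locally $\cH = [V \to W]$ for vector bundles $V$ and $W$, and $\VV(\cH)$ is the derived zero locus of a linear map on $V$. So $\cR$ is computed by the Koszul complex with terms
\[
	\Sym^{i}V \otimes \det V \otimes \wedge^{j}W^{\vee}\,[j - \rk V].
\]
This term has scalar weight $\epsilon(i + \rk V - j)$. We have $i + \rk V - j \ge h$, with equality only if $i = 0$ and $j = \rk W$. The resulting description of the extreme summand is global, by the Serre theorem for derived projectivizations (\cite{Jia22}).
\end{proof}

\subsection{Main example}

Fix a primitive class $v = (r, d)$ with $2 \le d < r$, and put $\mu = d/r$. We will use three open substacks of finite type:
\[
\begin{split}
	\fU_{0} &= \{E \in \fM(r, d) \mid E \mbox{ is stable}\},\\
	\fU_{1} &= \{E' \in \fM(r, d-1) \mid \deg G < \mu \,\rk G \mbox{ for all } 0 \ne G \subset E'\},\\
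	\fU_{2} &= \{E \in \fM(r, d) \mid \deg G < \mu \,\rk G + 1 \mbox{ for all } G \subset E\}.
\end{split}
\]
Each is a finite union of HN strata, and $\fU_{2}^{ss} = \fU_{0}$. An object of $\cA$ satisfying either inequality is automatically torsion-free.

For $A, B \in \Ku(Y)$, put $\cH_{A} = \cRHom(\cE, A)$, and let $\cC_{A, B}$ be the cone of the composition map
\begin{equation}\label{eqn:cone}
	\RHom(A, B) \otimes \cO \to \cH_{A}^{\vee} \otimes \cH_{B}.
\end{equation}
It has scalar weight zero. We use the same notation on $\fM(w)$ and on $\rM$.

\begin{proposition}\label{prop:enlarge}
For all $A, B \in \Ku(Y)$ and $\xi \in \Xi$, the restriction map
\[
	R\Gamma(\fU_{2}, \cC_{A, B} \otimes \lambda_{\xi}) \to R\Gamma(\fU_{0}, \cC_{A, B} \otimes \lambda_{\xi}) = R\Gamma(\rM, \cC_{A, B} \otimes \lambda_{\xi})
\]
is an isomorphism.
\end{proposition}

\begin{proof}
Consider a point $G_{1} \oplus \cdots \oplus G_{s}$ of $\fU_{2}$ as in Theorem \ref{thm:quantization}. The weight of $\lambda_{\xi}$ is zero since $\xi$ is numerically trivial. The weights of $\cC_{A, B}$ have the form $i - j$ with $1 \le i, j \le s$, so they are at least $-(s-1)$. By \eqref{eqn:eta}, it suffices to prove that $-\chi(G, E/G) \ge 2$ for each nonzero proper term $G$ of the HN filtration of an object $E \in \fU_{2}$.

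Let $(m, q)$ be the class of $G$. Then $0 < m < r$ and $\mu m < q < \mu m + 1$. It follows that $1 \le q \le d$ and $m - q < m(r-d)/r < r - d$. Therefore
\[
	-\chi(G, E/G) = m\big((r - d) - (m - q)\big) + q(d - q) \ge m + q(d - q).
\]
This is at least two if $m \ge 2$. If $m = 1$, then $q = 1$ and the right hand side is $d \ge 2$.
\end{proof}

\section{Vanishing of cohomology and embedding of the Kuznetsov component}\label{sec:embedding}

We deduce Theorem \ref{thm:embedding} from the following vanishing theorem, whose proof occupies the rest of the section.

\begin{theorem}\label{thm:vanishing}
Let $v$ be primitive with $\dim \rM > 5$. Then $R\Gamma(\rM, \cC_{A, B} \otimes P) = 0$ for all $A, B \in \Ku(Y)$ and all $P \in \Pic^{0}(\rM)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:embedding}]
By Theorem \ref{thm:vanishing} and the projection formula, every derived fiber of the Fourier--Mukai transform of $R\alpha_{*}\cC_{A, B}$ is zero. Hence $R\alpha_{*}\cC_{A, B} = 0$ (\cite{Muk81}). Since $F$ has the expected dimension, $\alpha$ is flat along $F$. Base change gives $R\Gamma(F, \cC_{A, B}|_{F}) = 0$, and \eqref{eqn:pushforward} gives $R\Gamma(F, \cO_{F}) = \CC$. By \eqref{eqn:cone}, the map $\RHom(A, B) \to \RHom(\Phi_{F}A, \Phi_{F}B)$ is an isomorphism.
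\end{proof}

\subsection{A spanning class}

The ideal sheaves of lines detect all objects of $\Ku(Y)$.

\begin{lemma}\label{lem:spanning}
If $C \in \Ku(Y)$ and $\RHom(I_{\ell}, C) = 0$ for every line $\ell$, then $C = 0$.
\end{lemma}

\begin{proof}
Since $\RHom(\cO_{Y}, C) = 0$, we have $\RHom(\cO_{\ell}, C) = 0$. The normal bundle of $\ell$ has trivial determinant, so $R\Gamma(\ell, C|_{\ell}) = 0$. Thus $C|_{\ell}$ is a direct sum of shifts of $\cO_{\ell}(-1)$. In particular, the dimensions of the cohomology groups of the derived fibers of $C$ are constant along each line. They are then constant on $Y$, because $Y$ is connected by chains of lines. It follows that the cohomology sheaves of $C(1)$ are vector bundles which are trivial on every line.

We claim that such a bundle $V$ is trivial. We have $c_{1}(V) = 0$. A saturated subsheaf of $V$ is a subbundle along a general line, so $V$ is slope semistable. Let $p$ and $q$ be the projections from the universal line to $\Sigma$ and $Y$. Then $q^{*}V \cong p^{*}W$ for a bundle $W$ on the surface $\Sigma$. For an ample divisor $D$ on $\Sigma$, we obtain
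\[
	c_{2}(V) \cdot q_{*}p^{*}D = p^{*}(c_{2}(W) \cdot D) = 0.
\]
Since $q_{*}p^{*}D$ is a positive multiple of the hyperplane class, $c_{2}(V)$ has degree zero. By \cite[Theorem 2]{Sim92}, $V$ is an iterated extension of stable bundles with vanishing Chern classes, and these are flat. The claim follows because $Y$ is simply connected and $\rH^{1}(Y, \cO_{Y}) = 0$.

As $\cO_{Y}(-1)$ is exceptional, $C$ is a direct sum of its shifts. But $\RHom(\cO_{Y}(1), C) = 0$ and $\Ext^{3}(\cO_{Y}(1), \cO_{Y}(-1)) \ne 0$. Hence $C = 0$.
\end{proof}

\subsection{The Hecke correspondence}\label{ssec:hecke}

Let $v = (r, d)$ be primitive with $2 \le d < r$. Fix a line $\ell$, an object $B \in \Ku(Y)$, and $\xi \in \Xi$. Put $I = I_{\ell}$. Let $\fX$ be the derived stack of exact triangles
\[
	E' \to E \xrightarrow{f} I \xrightarrow{g} E'[1]
\]
in $\Ku(Y)$ with fixed third term. It is the stack of pairs $(E, f)$, and also the stack of pairs $(E', g)$. Let $\cE$ and $\cE'$ be the two universal objects.

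For $i = 0, 2$, let $\fX_{i} \subset \fX$ be the open substack where $E \in \fU_{i}$. It is the total space of $\cH_{I}$ over $\fU_{i}$. By \eqref{eqn:ext2}, $\cH_{I}$ has amplitude in $[0, 1]$. Its rank is $r - d$ and its scalar weight is $-1$.

Let $\fX_{1} \subset \fX$ be the open substack where $E' \in \fU_{1}$. It is the total space of $\cN = \cRHom(I, \cE')[1]$ over $\fU_{1}$. Since $E'$ is torsion-free, $\cN$ has amplitude in $[0, 1]$. Its rank is $d - 1$ and its scalar weight is $+1$.

We write $\fX_{0}^{\circ} \subset \fX_{0}$ for the locus $f \ne 0$, and $\fX_{1}^{\circ} \subset \fX_{1}$ for the locus $g \ne 0$.

\begin{lemma}\label{lem:nested}
We have open inclusions $\fX_{0}^{\circ} \subset \fX_{1}^{\circ} \subset \fX_{2}$.
\end{lemma}

\begin{proof}
All three are open in $\fX$, so we may check the inclusions on points. Let $E$ be stable and $f \ne 0$. Since $I$ is simple, $f$ is surjective, and $E'$ is a proper subobject of $E$. By stability, $E' \in \fU_{1}$ and the extension does not split. This is the first inclusion.

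Now let $E' \in \fU_{1}$ and $g \ne 0$, and let $0 \ne G \subset E$. If $G \cap E' = 0$, then $G$ maps isomorphically to $I$ and splits the extension, which is impossible. So $G \cap E' \ne 0$, and
\[
	\deg G \le \deg (G \cap E') + 1 < \mu\, \rk G + 1.
\]
Hence $E \in \fU_{2}$.
\end{proof}

Consider the perfect complex $\cT = \cRHom(\cE', B) \otimes \lambda_{\xi}$ on $\fX$. Since $I$ is fixed, the line bundles $\lambda_{\xi}$ formed from $\cE$ and from $\cE'$ are isomorphic. The universal triangle gives an exact triangle
\begin{equation}\label{eqn:triangle}
	\RHom(I, B) \otimes \lambda_{\xi} \xrightarrow{f^{*}} \cRHom(\cE, B) \otimes \lambda_{\xi} \to \cT.
\end{equation}

\begin{proposition}\label{prop:retract}
The complex $R\Gamma(\rM, \cC_{I, B} \otimes \lambda_{\xi})$ is a direct summand of $R\Gamma(\fX_{1}^{\circ}, \cT)$.
\end{proposition}

\begin{proof}
For $i = 0, 2$, the first two terms of \eqref{eqn:triangle} are pulled back from $\fU_{i}$, where they have scalar weights $0$ and $-1$. Pushing forward along $\fX_{i} \to \fU_{i}$ tensors them with $\Sym\, \cH_{I}^{\vee}$. In scalar weight zero, the map $f^{*}$ becomes the map \eqref{eqn:cone} tensored with $\lambda_{\xi}$. Therefore
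\[
	R\Gamma(\fX_{i}, \cT) \cong R\Gamma(\fU_{i}, \cC_{I, B} \otimes \lambda_{\xi}),
\]
compatibly with restriction. By Proposition \ref{prop:enlarge}, the map $R\Gamma(\fX_{2}, \cT) \to R\Gamma(\fX_{0}, \cT)$ is an isomorphism.

Next, apply Lemma \ref{lem:punctured} to $\cH_{I}$. All scalar weights of $\cR$ are at most $d - r < 0$. They remain negative after tensoring with either of the first two terms of \eqref{eqn:triangle}. So $R\Gamma(\fX_{0}, \cT) \to R\Gamma(\fX_{0}^{\circ}, \cT)$ is an isomorphism as well.

Thus $R\Gamma(\fX_{2}, \cT) \to R\Gamma(\fX_{0}^{\circ}, \cT)$ is an isomorphism between two copies of $R\Gamma(\rM, \cC_{I, B} \otimes \lambda_{\xi})$. By Lemma \ref{lem:nested}, it factors through $R\Gamma(\fX_{1}^{\circ}, \cT)$.
\end{proof}

\begin{proposition}\label{prop:otherside}
If $d \ge 3$, then $R\Gamma(\fX_{1}^{\circ}, \cT) = 0$. If $d = 2$, then $R\Gamma(\fX_{1}^{\circ}, \cT) \cong R\Gamma(\fU_{1}, \cT \otimes \det \cN)$.
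\end{proposition}

\begin{proof}
The complex $\cT$ is pulled back from $\fU_{1}$, where it has scalar weight $-1$. So only the summand of $R\pi^{\circ}_{*}\cO$ of scalar weight one contributes. Apply Lemma \ref{lem:punctured} to $\cN$. The scalar weights of $\Sym\, \cN^{\vee}$ are at most zero, and those of $\cR$ are at least $d - 1$. Hence this summand is zero for $d \ge 3$, and it is $\det \cN$ for $d = 2$.
\end{proof}

\subsection{The class $(3, 2)$}

This subsection is needed only for three-dimensional fibers. Let $\rM' = \rM(3, 1)$, which has dimension eight, and let $\alpha'$ be its Abel--Jacobi map.

\begin{lemma}\label{lem:degeneracy}
Let $\ell'$ be a line and $B = \sS I_{\ell'}[-2]$. Then $R\Gamma(\rM', \cH_{B} \otimes \det \cH_{B} \otimes P) = 0$ for all $P \in \Pic^{0}(\rM')$.
\end{lemma}

\begin{proof}
The object $B$ is stable of class $(1, 1)$ and phase $1/3$. By \eqref{eqn:ext2}, we can write $\cH_{B} = [V \to W]$ with vector bundles in degrees $0$ and $1$. Since $\chi((3, 1), (1, 1)) = -1$, we have $\rk W = \rk V + 1$. Let $X$ be the zero scheme of $\cO(-1) \to W$ in the bundle of lines in $V$. It parametrizes objects $E \in \rM'$ with a nonzero map $e : E \to B$ up to scalar. Let $\rho : X \to \rM'$ be the projection.

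\textsf{Step 1.} $X$ is smooth of the expected dimension six.

The image of $e$ has rank one and slope in $(1/3, 1]$, so $e$ is surjective. Its kernel $K$ has class $(2, 0)$. It is semistable, because its subobjects have slope less than $1/3$. The section defining $X$ is transverse at $(E, e)$ if composition with $e$ maps $\Ext^{1}(E, E)$ onto $\Ext^{1}(E, B)$. The cokernel embeds into $\Ext^{2}(E, K)$. This group vanishes by \eqref{eqn:ext2}, since $K$ has phase zero and $E$ has phase less than $1/3$.

\textsf{Step 2.} The locus in $X$ where $K$ is not stable has dimension at most five.

In this case $K$ has a stable subobject $K_{1}$ with stable quotient $K_{2}$, both in the surface $\rM(1, 0)$. The object $Q = E/K_{1}$ is an extension of $B$ by $K_{2}$. It is nonsplit because $E$ is stable, and therefore it is stable of class $(2, 1)$. By \eqref{eqn:ext2} and the Euler form, $\Ext^{1}(B, K_{2})$ has dimension one, except for the single object $K_{2} = \sS B[-2]$, where it has dimension two. So the extensions $Q$ form a family of dimension two. In the same way $\dim \Ext^{1}(Q, K_{1}) = 2$. The pair $(E, e)$ is determined by the extension $Q$, by $K_{1}$, and by a point of $\PP\Ext^{1}(Q, K_{1})$. This gives at most $2 + 2 + 1 = 5$ parameters.

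\textsf{Step 3.} $R(\alpha'\rho)_{*}\cO_{X} \cong \cO_{J}$.

If $K$ is stable of class $(2, 0)$, then $\dim \Ext^{1}(B, K) = 2$. Every nonsplit extension of $B$ by $K$ is stable, since a destabilizing subobject would map isomorphically onto $B$. So the open subset of $X$ where $K$ is stable is a $\PP^{1}$-fibration over the moduli space of stable objects of class $(2, 0)$. A power of $\sS$ identifies this base with the stable locus of $\rM(2[I_{\ell}])$, compatibly with the Abel--Jacobi maps up to sign and translation. The latter is the moduli space of stable instanton sheaves of minimal charge (\cite{Qin23}), which is irreducible and maps birationally to $J$ (\cite{Dru00}). By Steps 1 and 2, $X$ is irreducible and the general fiber of $X \to J$ is $\PP^{1}$. Now apply \cite[Theorem 7.1]{Kol86}.

\textsf{Step 4.} Pushing forward the Koszul resolution of $\cO_{X}$ gives the Eagon--Northcott complex (\cite[Appendix B.2]{Laz04})
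\[
	R\rho_{*}\cO_{X} \cong [\,V \otimes \det \cH_{B} \to W \otimes \det \cH_{B} \to \cO_{\rM'}\,].
\]
Thus $\cH_{B} \otimes \det \cH_{B}$ is a shift of the cone of $\cO_{\rM'} \to R\rho_{*}\cO_{X}$. By Step 3 and \eqref{eqn:pushforward}, it is annihilated by $R\alpha'_{*}$. We conclude by Lemma \ref{lem:pic0}.
\end{proof}

\begin{corollary}\label{cor:smallcase}
If $v = (3, 2)$, then $R\Gamma(\fX_{1}^{\circ}, \cT) = 0$ for all $\ell$, $B$ and $\xi$.
\end{corollary}

\begin{proof}
The stack $\fU_{1}$ has one unstable HN type, with $G_{1}$ and $G_{2}$ of classes $(2, 1)$ and $(1, 0)$. For this type $\eta = 2$. Since $\cT \otimes \det \cN$ has scalar weight zero, we may compute its weights using the action with weight $0$ on $G_{1}$ and weight $1$ on $G_{2}$. Then $\cT$ has weights in $\{0, -1\}$, and $\det \cN$ has weight $-\chi(I, G_{2}) = 0$. By Proposition \ref{prop:otherside} and Theorem \ref{thm:quantization},
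\[
	R\Gamma(\fX_{1}^{\circ}, \cT) \cong R\Gamma(\rM', \cH_{B} \otimes \det \cN \otimes \lambda_{\xi}).
\]
By adjunction, the right hand side is $\RHom(C, B)$ for an object $C \in \Ku(Y)$ independent of $B$. For $B = \sS I_{\ell'}[-2]$, Serre duality gives $\det \cH_{B} \cong (\det \cRHom(I_{\ell'}, \cE'))^{-1}$. This differs from $\det \cN$ by an element of $\Pic^{0}(\rM')$. So Lemma \ref{lem:degeneracy} implies that $\RHom(I_{\ell'}, C)^{*} \cong \RHom(C, \sS I_{\ell'}) = 0$ for all $\ell'$. By Lemma \ref{lem:spanning}, $C = 0$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
The statement is invariant under $\sS$ and shifts. It is also invariant under $\DD$. Indeed, $\cRHom(\DD\cE, A) \cong \cH_{\sS\DD A}^{\vee}$, so the complex $\cC_{A, B}$ for the family $\DD\cE$ is the complex $\cC_{\sS\DD B, \sS\DD A}$ for $\cE$. Hence we may assume that $v$ is as in Lemma \ref{lem:reduction}.

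Fix $B$ and $P$. The functor $\Phi : A \mapsto \cH_{A}$ from $\Ku(Y)$ to $\rD^{b}(\rM)$ has a right adjoint $\Phi^{!}$. Let $C$ be the cone of the natural map $B \otimes R\Gamma(\rM, P) \to \Phi^{!}(\Phi B \otimes P)$. Then
\[
	R\Gamma(\rM, \cC_{A, B} \otimes P) \cong \RHom(A, C)
\]
for all $A$. By Lemma \ref{lem:pic0}, $P = \lambda_{\xi}$ for some $\xi \in \Xi$. Propositions \ref{prop:retract} and \ref{prop:otherside} and Corollary \ref{cor:smallcase} show that $\RHom(I_{\ell}, C) = 0$ for every $\ell$. By Lemma \ref{lem:spanning}, $C = 0$.
\end{proof}

\section{Geometry of the Abel--Jacobi fibers}\label{sec:applications}

Throughout this section, $F = \alpha^{-1}(c)$ is a smooth fiber. Recall that $R\Gamma(F, \cO_{F}) = \CC$.

\subsection{Cohomology of the tangent and cotangent bundles}

A fully faithful universal family relates Hochschild cohomology to the tangent bundle of the moduli space. This principle is used for Hilbert squares in \cite{BFR19}. We apply it to Hochschild homology as well.

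\begin{proposition}\label{prop:hochschild}
\leavevmode
\begin{enumerate}
\item $h^{1}(F, T_{\rM}|_{F}) = 10$, and the other cohomology groups of $T_{\rM}|_{F}$ vanish.
\item $h^{q}(F, \Omega_{\rM}|_{F}) = 5, 1, 5$ for $q = 0, 1, 2$, and it is zero for $q \ge 3$.
\item The restriction $\rH^{q}(\rM, \Omega_{\rM}) \to \rH^{q}(F, \Omega_{\rM}|_{F})$ is surjective for all $q$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eqn:ext2}, a stable object has no self-extensions of degree at least two. So the identity and the Kodaira--Spencer map give an isomorphism
\[
	\cO_{\rM} \oplus T_{\rM}[-1] \cong \cRHom(\cE, \cE).
\]
Since $\Ku(Y)$ is smooth and proper, the assignment $\cG \mapsto \cRHom(\cG, -)$ is an anti-equivalence from families of objects of $\Ku(Y)$ over $F$ to dg functors $\Ku(Y) \to \Perf(F)$ (\cite{Toe07}). It sends $\cE|_{F}$ to $\Phi_{F}$ and $\sS^{-1}\cE|_{F}$ to $\Phi_{F}\sS$. By Theorem \ref{thm:embedding}, composition with $\Phi_{F}$ preserves complexes of natural transformations. Using Serre duality in the second line, we obtain
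\[
\begin{split}
	\RHom(\mathrm{id}, \mathrm{id}) &\cong \RHom(\Phi_{F}, \Phi_{F}) \cong R\Gamma(F, \cRHom(\cE, \cE)) \cong \CC \oplus R\Gamma(F, T_{\rM}|_{F})[-1],\\
	\RHom(\mathrm{id}, \sS) &\cong \RHom(\Phi_{F}, \Phi_{F}\sS) \cong R\Gamma(F, \cRHom(\cE, \cE)^{\vee}) \cong \CC \oplus R\Gamma(F, \Omega_{\rM}|_{F})[1].
\end{split}
\]
The left hand sides are the Hochschild cohomology and homology of $\Ku(Y)$. The first is $\CC \oplus \CC^{10}[-2]$ by \cite[Theorem 8.9]{Kuz09}. The second is $\CC^{5}[1] \oplus \CC^{2} \oplus \CC^{5}[-1]$, by additivity (\cite{Kuz09}) and the Hodge numbers of $Y$. This proves (1) and (2). The functor $\Phi_{F}$ factors through $\rD^{b}(\rM)$, so the second isomorphism factors through $R\Gamma(\rM, \cRHom(\cE, \cE)^{\vee})$. This proves (3).
\end{proof}

\begin{corollary}\label{cor:hodge}
We have $h^{1}(F, T_{F}) = 15$ and $\rH^{i}(F, T_{F}) = 0$ for $i \ne 1$. Moreover, $h^{1, 1}(F) = 1$, $h^{1, 2}(F) = 5$, and $h^{1, q}(F) = 0$ for all other $q$. The correspondence $\ch_{3}(\cE)$ induces an isomorphism of Hodge structures
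\[
	\gamma : \rH^{3}(Y, \QQ) \to \rH^{3}(F, \QQ).
\]
\end{corollary}

\begin{proof}
The numerical statements follow from Proposition \ref{prop:hochschild}, the sequence
\begin{equation}\label{eqn:normal}
	0 \to T_{F} \to T_{\rM}|_{F} \to T_{c}J \otimes \cO_{F} \to 0,
\end{equation}
and its dual. Since $h^{0, 3}(F) = 0$, we get $b_{3}(F) = 10$. Proposition \ref{prop:hochschild} (3) and Hodge symmetry show that $\rH^{3}(\rM, \QQ) \to \rH^{3}(F, \QQ)$ is surjective. Because the K\"unneth components of $\ch(\cE)$ generate the cohomology ring, $\rH^{3}(\rM, \QQ)$ is spanned by the image of $\rH^{3}(Y, \QQ)$ under $\ch_{3}(\cE)$ and by multiples of classes of degree one. The latter vanish on $F$, since $b_{1}(F) = 0$. So $\gamma$ is a surjection between spaces of dimension ten.
\end{proof}

\subsection{Varying the cubic}

Let $U \subset |\cO_{\PP^{4}}(3)|$ be the space of smooth cubics. The stability conditions $\sigma$ form a family over $U$, and there is a proper relative moduli space $\cM \to U$ (\cite[Sections 21 and 26]{BLM21}). It is smooth over $U$ because $\Ext^{2}(E, E) = 0$ for stable $E$. The second Chern class in Deligne cohomology defines a proper holomorphic map $\cM \to \cJ$ to a torsor under the family of intermediate Jacobians.

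Let $\cJ^{\circ} \subset \cJ$ be the set of regular values. It parametrizes the pairs $(Y, c)$ with smooth fiber $F$. Its complement is a proper closed analytic subset, and $\cJ \to U$ is a torus bundle. Thus $\pi_{1}(\cJ^{\circ}) \to \pi_{1}(U)$ is surjective.

A universal family exists locally over $U$. Twisting it by a line bundle does not change $\gamma$, since $b_{1}(F) = 0$. Hence $\gamma$ is an isomorphism of variations of rational Hodge structure over $\cJ^{\circ}$.

\begin{proof}[Proof of Theorem \ref{thm:torelli}]
By Corollary \ref{cor:hodge}, $b_{2}(F) = 1$. Fix an ample class $H$ on $\rM$ and write $c_{1}(F) = tH|_{F}$. The number $t$ is constant on the connected set of regular values of $\alpha$, and so is the divisibility of $c_{1}(F)$. By Theorem \ref{thm:LLPZ}, $F$ is Fano and $K_{F}$ is primitive. Since the Picard group of a Fano manifold is torsion-free, $\Pic(F) = \ZZ K_{F}$.

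Put $\Lambda = \rH^{3}(Y, \ZZ)$, and let $\Lambda' \subset \Lambda_{\QQ}$ be the lattice corresponding under $\gamma$ to $\rH^{3}(F, \ZZ)$ modulo torsion. By the discussion above, $\Lambda'$ is invariant under the monodromy group of cubic threefolds. We use the following standard facts (\cite[Chapters 2 and 3]{Voi03}). The intersection form on $\Lambda$ is unimodular. The vanishing cycles $\delta$ generate $\Lambda$ and form one orbit up to sign. The transvections $x \mapsto x \pm \langle x, \delta\rangle\delta$ belong to the monodromy group, which acts absolutely irreducibly.

Rescale $\gamma$ so that $\Lambda' \subset \Lambda$ and $\Lambda' \not\subset m\Lambda$ for all $m \ge 2$. The ideal $\langle \Lambda', \delta \rangle = m\ZZ$ is independent of $\delta$. By unimodularity $\Lambda' \subset m\Lambda$, so $m = 1$. Applying the transvection to an element $x \in \Lambda'$ with $\langle x, \delta\rangle = 1$, we find $\delta \in \Lambda'$. Thus $\Lambda' = \Lambda$, and the intermediate Jacobian of $F$ is $J$.

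Since $b_{1}(F) = 0$, the form $(x, y) \mapsto \int_{F} x\, y\, c_{1}(F)^{\dim F - 3}$ polarizes $\rH^{3}(F, \QQ)$. Its pull-back by $\gamma$ is monodromy invariant, hence a multiple of the intersection form. Therefore $F$ determines $J$ as a principally polarized abelian variety. By the Torelli theorem of \cite{CG72}, it determines $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deformation}]
The cohomology of $T_{F}$ was computed in Corollary \ref{cor:hodge}. Choose a ten-dimensional germ in $U$ which is a universal deformation of $Y$. Its preimage in $\cJ^{\circ}$ is smooth of dimension $15$. Since $h^{0}(T_{F}) = 0$ and $h^{1}(T_{F}) = 15$, it suffices to show that the Kodaira--Spencer map of the family of fibers over this preimage is injective at $(Y, c)$.

Let $\tau$ be a tangent vector in the kernel. The derivative of the period map of $\rH^{3}(F)$ vanishes along $\tau$. Via $\gamma$, the same holds for $\rH^{3}(Y)$. By the infinitesimal Torelli theorem for cubic threefolds (\cite[Chapter 6]{Voi03}), $\tau$ lies in $T_{c}J$. On $T_{c}J$, the Kodaira--Spencer map is the connecting homomorphism of \eqref{eqn:normal}. It is injective because $\rH^{0}(F, T_{\rM}|_{F}) = 0$. Hence $\tau = 0$.
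\end{proof}

\begin{remark}
If $\dim F = 3$, then $F$ is a prime Fano threefold of index one with $h^{1, 2} = 5$, so it has degree $14$. For such a threefold the complement of the Kuznetsov component is generated by two exceptional bundles (\cite{Kuz04}). We do not describe the complement of $\Ku(Y)$ in higher dimensions.
\end{remark}

\begin{question}
Does $\rD^{b}(F)$ admit a semiorthogonal decomposition whose components are built from tensor powers of $\Ku(Y)$ and from $\rD^{b}(J)$, in analogy with the decomposition of \cite{TT24} for rank two bundles on a curve?
\end{question}

\begin{thebibliography}{BMMS12}

\bibitem[AHLH23]{AHLH23}
J. Alper, D. Halpern-Leistner, and J. Heinloth, Existence of moduli spaces for algebraic stacks. {\em Invent. Math.} 234 (2023), 949--1038.

\bibitem[BLM+21]{BLM21}
A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry, and P. Stellari, Stability conditions in families. {\em Publ. Math. Inst. Hautes \'Etudes Sci.} 133 (2021), 157--325.

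\bibitem[BLMS23]{BLMS23}
A. Bayer, M. Lahoz, E. Macr\`i, and P. Stellari, Stability conditions on Kuznetsov components. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} (4) 56 (2023), 517--570.

\bibitem[Bea95]{Bea95}
A. Beauville, Sur la cohomologie de certains espaces de modules de fibr\'es vectoriels. {\em Geometry and analysis (Bombay, 1992)}, 37--40, Tata Inst. Fund. Res., 1995.

\bibitem[BFR19]{BFR19}
P. Belmans, L. Fu, and T. Raedschelders, Hilbert squares: derived categories and deformations. {\em Selecta Math. (N.S.)} 25 (2019), Paper No. 37.

\bibitem[BM19]{BM19}
P. Belmans and S. Mukhopadhyay, Admissible subcategories in derived categories of moduli of vector bundles on curves. {\em Adv. Math.} 351 (2019), 653--675.

\bibitem[BMMS12]{BMMS12}
M. Bernardara, E. Macr\`i, S. Mehrotra, and P. Stellari, A categorical invariant for cubic threefolds. {\em Adv. Math.} 229 (2012), 770--803.

\bibitem[CG72]{CG72}
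C. H. Clemens and P. A. Griffiths, The intermediate Jacobian of the cubic threefold. {\em Ann. of Math.} (2) 95 (1972), 281--356.

\bibitem[Dru00]{Dru00}
S. Druel, Espace des modules des faisceaux de rang 2 semi-stables de classes de Chern $c_{1} = 0$, $c_{2} = 2$ et $c_{3} = 0$ sur la cubique de $\PP^{4}$. {\em Internat. Math. Res. Notices} (2000), no. 19, 985--1004.

\bibitem[FP23]{FP23}
S. Feyzbakhsh and L. Pertusi, Serre-invariant stability conditions and Ulrich bundles on cubic threefolds. {\em \'Epijournal G\'eom. Alg\'ebrique} 7 (2023).

\bibitem[FK18]{FK18}
A. Fonarev and A. Kuznetsov, Derived categories of curves as components of Fano manifolds. {\em J. London Math. Soc.} (2) 97 (2018), 24--46.

\bibitem[HL16]{HL16}
D. Halpern-Leistner, The equivariant Verlinde formula on the moduli of Higgs bundles. Preprint, arXiv:1608.01754.

\bibitem[HL20]{HL20}
D. Halpern-Leistner, Derived $\Theta$-stratifications and the $D$-equivalence conjecture. Preprint, arXiv:2010.01127.

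\bibitem[Jia22]{Jia22}
Q. Jiang, Derived projectivizations of complexes. Preprint, arXiv:2202.11636.

\bibitem[Kol86]{Kol86}
J. Koll\'ar, Higher direct images of dualizing sheaves. I. {\em Ann. of Math.} (2) 123 (1986), 11--42.

\bibitem[Kuz04]{Kuz04}
A. Kuznetsov, Derived categories of cubic and $V_{14}$ threefolds. {\em Proc. Steklov Inst. Math.} 246 (2004), 171--194.

\bibitem[Kuz09]{Kuz09}
A. Kuznetsov, Hochschild homology and semiorthogonal decompositions. Preprint, arXiv:0904.4330.

\bibitem[Laz04]{Laz04}
R. Lazarsfeld, {\em Positivity in algebraic geometry. I.} Springer-Verlag, Berlin, 2004.

\bibitem[LM21]{LM21}
K.-S. Lee and H.-B. Moon, Positivity of the Poincar\'e bundle on the moduli space of vector bundles and its applications. Preprint, 2021.

\bibitem[LM23]{LM23}
K.-S. Lee and H.-B. Moon, Derived categories of symmetric products and moduli spaces of vector bundles on a curve. Preprint, arXiv:2309.15412.

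\bibitem[LLPZ24]{LLPZ24}
C. Li, Y. Lin, L. Pertusi, and X. Zhao, Higher dimensional moduli spaces on Kuznetsov components of Fano threefolds. Preprint, arXiv:2406.09124.

\bibitem[Muk81]{Muk81}
S. Mukai, Duality between $D(X)$ and $D(\hat{X})$ with its application to Picard sheaves. {\em Nagoya Math. J.} 81 (1981), 153--175.

\bibitem[MN68]{MN68}
D. Mumford and P. Newstead, Periods of a moduli space of bundles on curves. {\em Amer. J. Math.} 90 (1968), 1200--1208.

\bibitem[Nar17]{Nar17}
M. S. Narasimhan, Derived categories of moduli spaces of vector bundles on curves. {\em J. Geom. Phys.} 122 (2017), 53--58.

\bibitem[NR75]{NR75}
M. S. Narasimhan and S. Ramanan, Deformations of the moduli space of vector bundles over an algebraic curve. {\em Ann. of Math.} (2) 101 (1975), 391--417.

\bibitem[PY22]{PY22}
L. Pertusi and S. Yang, Some remarks on Fano three-folds of index two and stability conditions. {\em Int. Math. Res. Not. IMRN} (2022), no. 17.

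\bibitem[Qin23]{Qin23}
X. Qin, Bridgeland stability of minimal instanton bundles on Fano threefolds. {\em J. Math. Soc. Japan} 75 (2023).

\bibitem[Sim92]{Sim92}
C. Simpson, Higgs bundles and local systems. {\em Publ. Math. Inst. Hautes \'Etudes Sci.} 75 (1992), 5--95.

\bibitem[Tel00]{Tel00}
C. Teleman, The quantization conjecture revisited. {\em Ann. of Math.} (2) 152 (2000), 1--43.

\bibitem[TT24]{TT24}
J. Tevelev and S. Torres, The BGMN conjecture via stable pairs. {\em Duke Math. J.} 173 (2024).

\bibitem[To\"e07]{Toe07}
B. To\"en, The homotopy theory of dg-categories and derived Morita theory. {\em Invent. Math.} 167 (2007), 615--667.

\bibitem[TV07]{TV07}
B. To\"en and M. Vaqui\'e, Moduli of objects in dg-categories. {\em Ann. Sci. \'Ecole Norm. Sup.} (4) 40 (2007), 387--444.

\bibitem[Voi03]{Voi03}
C. Voisin, {\em Hodge theory and complex algebraic geometry. II.} Cambridge University Press, Cambridge, 2003.

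\end{thebibliography}

\end{document}
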